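\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[sc]{titlesec}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\newtheorem{klemma}[theorem]{\sc Key-Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{\sc Definition}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\seg}{\mathrm{seg}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\title{\sc Lower envelopes of polynomials:\\ a factor $2^{\alpha(n)}$ for every two degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\begin{center}\parbox{4.5in}{{\sc Abstract.}
The pointwise minimum of $n$ real polynomials of degree $s$ has at most $\lambda_s(n)$ pieces, where $\lambda_s(n)$ is the maximal length of a Davenport--Schinzel sequence of order $s$. It is an old problem how much of the superlinear growth of $\lambda_s(n)$ can be realised by polynomials. The best lower bound in the literature, for any fixed degree, is $\Omega(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function.

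\hspace{1em}We prove that, for every $t\ge1$, the minimum of $n$ polynomials of degree $2t+2$, or of $n$ polynomial segments of degree $2t$, can have $\Omega(n\,2^{t\alpha(n)})$ pieces. Thus sextics exceed $\lambda_5(n)$ by an unbounded factor, and no bound $O(n\,C^{\alpha(n)})$ with an absolute constant $C$ holds in all degrees. The lower bounds carry over to solutions of linear differential equations and to algebraic arcs. For arcs of conics we get $\Omega(n\,4^{\alpha(n)})$.

\hspace{1em}The main step is a doubling construction in every even degree $d$. It arranges approximate copies of any given family of polynomials of degree $d-1$ along a lower envelope of polynomials of degree $d$, each of which serves two copies.
}\end{center}
}

\section*{\sc Introduction}

\subsection{}
The {\it lower envelope} of real functions $f_1,\dots,f_n$ is their pointwise minimum. Its {\it complexity} is the least number of intervals into which the domain can be divided so that on each of them the envelope coincides with one of the $f_i$. Denote by $E_s(n)$ the maximal complexity for $n$ polynomials of degree at most $s$. A {\it polynomial segment} is a polynomial restricted to a compact interval and set equal to $+\infty$ outside it. Denote by $E^\seg_s(n)$ the maximal complexity for $n$ segments of degree at most $s$.

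Davenport and Schinzel [DS] met this problem for solutions of a linear differential equation. They relaxed it to a problem on sequences. Let $\lambda_s(n)$ be the maximal length of a sequence on $n$ letters with no two equal neighbours and no alternating subsequence $abab\dots$ of length $s+2$. Then
$$
E_s(n)\le\lambda_s(n),\qquad E^\seg_s(n)=O(\lambda_{s+2}(n)),
$$
see [SA]. The relaxed problem is well understood. By the work of Hart and Sharir [HS], Agarwal, Sharir and Shor [ASS], Nivasch [N] and Pettie [P],
$$
\lambda_3(n)=\Theta(n\alpha(n)),\quad \lambda_4(n)=\Theta(n2^{\alpha(n)}),\quad \lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)}),
$$
and $\lambda_s(n)=n\,2^{(1+o(1))\alpha(n)^t/t!}$ for $s\ge6$, where $t=\lfloor (s-2)/2\rfloor$.

Much less is known about the geometric problem. Wiernik and Sharir [WS] proved that $E^\seg_1(n)=\Theta(n\alpha(n))$. Shor [Sh] gave a simpler construction, presented in [SA] and [M]. He also obtained $E_4(n)=\Omega(n\alpha(n))$; we quote this unpublished result from [G]. We know of no lower bound in the literature, for polynomials or segments of any fixed degree, that grows faster than $n\alpha(n)$. The realisation of sequences of higher order by polynomials and by polynomial segments is listed as open in [P, Sect.~8], and the conjecture $E_4(n)=\Theta(n2^{\alpha(n)})$ is recorded in [G].

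\subsection{}
Our main result is a lower bound which keeps growing with the degree.

\vspace{2mm}
\noindent{\sc Theorem 1.} {\it For every integer $t\ge1$ there is $c_t>0$ such that, for all $n$,}
$$
E_{2t+2}(n)\ge c_t\,n\,2^{t\alpha(n)},\qquad E^\seg_{2t}(n)\ge c_t\,n\,2^{t\alpha(n)}.
$$

For $t=1$ this matches $\lambda_4(n)$. For $t=2$ it gives $E_6(n)=\Omega(n4^{\alpha(n)})$, so $E_6(n)/\lambda_5(n)\to\infty$. Letting $t$ grow, we see that there is no constant $C$ such that $E_s(n)=O_s(nC^{\alpha(n)})$ for every $s$. We prove no new upper bound, and the exact order of $E_s(n)$ for $s\ge5$ is not determined here.

Theorem 1 follows by iterating a statement which applies to an arbitrary family of polynomials. Call an interval $[x,x']$ a {\it switch} of a family of functions if one function is strictly lowest at $x$ and a different one is strictly lowest at $x'$. A family with $q$ disjoint switches has a lower envelope of complexity greater than $q$.

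\vspace{2mm}
\noindent{\sc Theorem 2.} {\it For every even $d\ge2$ there is an integer $c$ with the following property. Suppose that $m\ge2$ polynomials of degree at most $d$ have $q$ disjoint switches, and let $k\ge1$. Then, for some $n$ with $m\le n\le F_{k+c}(m)$, there are $n$ polynomials of degree at most $d+2$ with $2^k(q/m)\,n$ disjoint switches. The same conclusion holds with $n$ segments of degree at most $d$.}

\vspace{2mm}
Here $F_k$ is the $k$-th function of the Ackermann hierarchy, see Section \ref{notations}. Switches are stable under perturbation, so the bounds pass to other families of curves. The first case below is the setting of [DS], and the third is a standard problem on moving points, see [A].

\vspace{2mm}
\noindent{\sc Theorem 3.} {\it A lower envelope of complexity $\Omega(n\,2^{t\alpha(n)})$ is attained by
\begin{itemize}
\item[(i)] $n$ solutions of any given equation $y^{(N)}+a_1y^{(N-1)}+\dots+a_Ny=0$ of order $N\ge5$ with continuous real coefficients on an open interval, with $t=\lfloor(N-3)/2\rfloor$;
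\item[(ii)] $n$ arcs of plane algebraic curves of degree $e\ge2$, with $t=\lfloor(e^2+3e-2)/4\rfloor$, and $n$ circular arcs, with $t=1$;
\item[(iii)] the distances to the origin of $n$ points in the plane whose coordinates are polynomials of degree at most $e$ in time, where $e\ge2$, with $t=e-1$.
\end{itemize}}

\subsection{}
We describe the method. We start with a finite family of polynomials, called the pattern. We build a lower envelope containing many rescaled approximate copies of it, called blocks. Each curve serves in $\mu$ blocks, so the number of switches per curve is multiplied by $\mu$.

The passage from $\mu=2^{k-1}$ to $\mu=2^k$ is a double recursion. Its combinatorial form is due to Agarwal, Sharir and Shor [ASS], and our version is closest to the simplification by Nivasch [N, Sect.~7]. The device of inserting small copies of one configuration near the multiple points of another comes from [WS] and [Sh]. Shor's bound for quartics is the precedent for passing from segments to polynomials of higher degree.

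The recursion needs one geometric input, the case $\mu=2$ for a pattern of degree $d-1$, using curves of degree only $d$. This is Key-Lemma \ref{key}. For $d=2$ it is easy: one bends $m$ lines into $m$ parabolas with a common axis and gets two mirror copies of the pattern. For $d\ge4$ this cannot be imitated. Informally, the difference of two curves of a block has $d-1$ roots near that block, so two curves of degree $d$ can share only one block. We therefore need many blocks, with each curve meeting different partners in its two blocks. There are then many more contact conditions than free coefficients.

We satisfy these conditions approximately, by induction on the degree. We first solve the problem for the derivatives, and then absorb the constants of integration into new blocks placed far away. For fixed $d$, the size of the result is a primitive recursive function of the size of the pattern. This costs only a bounded number of levels of the Ackermann hierarchy, and hence only a constant factor in Theorem 1.

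\subsection{\sc Organisation of the paper}
Section \ref{secsystems} introduces systems of blocks. In Section \ref{secdoubling} we state the Key-Lemma and prove it for $d=2$. The general case is proved in Section \ref{secgeneral}, and the later sections use only the statement of the Key-Lemma. Section \ref{secrecursion} constructs systems of multiplicity $2^k$. Theorems 1, 2 and 3 are deduced in Section \ref{secbounds}. The Appendix estimates the number of blocks.

\subsection{\sc Notations}\label{notations}
We write $[m]=\{1,\dots,m\}$. The space of real polynomials of degree at most $e$ is $V_e$, with $V_{-1}=0$. The norm $\|f\|$ of a polynomial is the sum of the absolute values of its coefficients. Families of functions are always indexed, and functions with different indices count as different.

We write $F^{\circ r}$ for the $r$-th iterate of $F$, and put
$$
F_0(m)=m+1,\qquad F_{k+1}(m)=F_k^{\circ m}(m),\qquad \alpha(n)=\min\{k\ge1: F_k(k)\ge n\}.
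$$
The usual versions of $\alpha$ differ from one another by $O(1)$, see [N], [P]. This affects only the constants in our bounds.

\section{\sc Systems of blocks}\label{secsystems}

\subsection{\sc The groups $G_d$}
Let $d\ge0$. Denote by $G_d$ the group of transformations of the plane
$$
\gamma=(p,\delta,g)\colon\ (x,y)\mapsto\big(p+\delta x,\ \delta^dy+g(p+\delta x)\big),
$$
where $p\in\RR$, $\delta\ne0$ and $g\in V_{d-1}$. It acts on the line by $\gamma x=p+\delta x$, and on functions through their graphs. Explicitly,
\begin{equation}\label{zoom}
(\gamma^{-1}f)(z)=\delta^{-d}(f-g)(p+\delta z).
\end{equation}
For $e\ge d-1$, the action on $V_e$ is by affine homeomorphisms. On $V_d$ it preserves the coefficient of $x^d$. If $d$ is even, it preserves the vertical order of graphs.

For $h\in V_{d-1}$ we write $\gamma+h=(p,\delta,g+h)$. Then $(\gamma+h)^{-1}(f+h)=\gamma^{-1}f$.

\subsection{\sc Systems}
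A {\it pattern} is a family $P=(P_1,\dots,P_m)$ of elements of $V_d$, with $m\ge1$. Throughout, $T\subset\RR$ is a finite non-empty set and $\eps>0$.

\begin{defn}\label{defsystem}
A {\it $(P,T,\eps)$-system} of level $d$ and multiplicity $\mu$ consists of a finite non-empty family $(f_a)_{a\in A}$ of polynomials or polynomial segments, called the {\it shared curves}, and a finite set $B$ of {\it blocks}. Each block $\beta$ carries an element $\gamma_\beta\in G_d$ and an injection $\iota_\beta\colon[m]\to A$. We call $f_{\iota_\beta(j)}$ the $j$-th {\it member} of $\beta$. The points of $\gamma_\beta T$ are the {\it test points} of $\beta$, and their convex hull is the {\it window} of $\beta$. We require:
\begin{itemize}
\item[(S1)] each shared curve is a member of exactly $\mu$ blocks;
\item[(S2)] the $j$-th member $f$ of $\beta$ is finite at the test points of $\beta$, and $\|\gamma_\beta^{-1}f-P_j\|<\eps$;
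\item[(S3)] the windows are pairwise disjoint.
\end{itemize}
For a segment, the norm in (S2) refers to the underlying polynomial.
\end{defn}

By (S1), $\mu|A|=m|B|$. When we construct a system for an arbitrary $\eps$, we may reorder the pattern and perturb it slightly. Indeed, if $\|\tilde P_j-P_j\|<\eps/2$ for all $j$, then a $(\tilde P,T,\eps/2)$-system is a $(P,T,\eps)$-system.

\subsection{\sc Curves and visibility}
Now let $d\ge2$ be even. We treat two settings at once.
\begin{itemize}
\item In the {\it polynomial setting}, a {\it short curve} is a polynomial of degree exactly $d+2$ with positive leading coefficient. To {\it shorten} $f\in V_d$ means to replace it by $f+\kappa x^{d+2}$, with $\kappa>0$ small.
\item In the {\it segment setting}, a {\it short curve} is a segment of degree at most $d$. To {\it shorten} $f\in V_d$ means to restrict it to $[-1/\kappa,1/\kappa]$, with $\kappa>0$ small.
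\end{itemize}
In either setting, a {\it curve} is an element of $V_d$ or a short curve. Put
$$
\lc(f)=\lim_{|x|\to\infty}f(x)/x^d .
$$
This is the coefficient of $x^d$ if $f\in V_d$, and it is $+\infty$ if $f$ is short. The group $G_d$ acts on curves and preserves $\lc$.

\begin{defn}
Consider a system whose shared curves are curves in this sense. Let $R$ be a further finite family of curves, possibly empty, called the {\it passengers}. The {\it total family} consists of the shared curves and of the curves $\gamma_\beta r$, one for each $\beta\in B$ and $r\in R$. The {\it own curves} of $\beta$ are its members and the curves $\gamma_\beta r$, $r\in R$. The system is {\it exposed with $R$} if
\begin{itemize}
\item[(S4)] at each test point of each block $\beta$, the minimum of the total family is attained only by own curves of $\beta$.
\end{itemize}
We say that $R$ {\it dominates} $P$ if $\lc(r)>\lc(P_j)$ for all $r\in R$ and all $j$.
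\end{defn}

\begin{remark}\label{open}
The minimum in (S4) is finite by (S2). Thus (S2) and (S4) amount to finitely many strict inequalities. They persist if some curves lying in $V_d$ are replaced by curves which are finite at all test points and have sufficiently close underlying polynomials. In particular, shared curves lying in $V_d$ can always be shortened.
\end{remark}

We shall use the following elementary fact twice.

\begin{lemma}\label{lines}
Let $W_1,\dots,W_N$ be disjoint compact intervals, ordered from left to right, and let $\tau_1<\dots<\tau_N$. There are $\ell_1,\dots,\ell_N\in V_1$ such that $\ell_i$ has slope $-\tau_i$, and $\ell_i<\ell_j$ on $W_i$ for all $j\ne i$.
\end{lemma}
\begin{proof}
Choose the constant terms successively, so that $\ell_i$ and $\ell_{i+1}$ cross strictly between $W_i$ and $W_{i+1}$. On $W_i$ we then have $\ell_1>\dots>\ell_i<\dots<\ell_N$.
\end{proof}

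\section{\sc Doubling, and the case $d=2$}\label{secdoubling}

\subsection{\sc The statement}
Call a pattern $P$ {\it flat} if $\lc(P_1)=\dots=\lc(P_m)$.

\begin{klemma}\label{key}
Let $d\ge2$ be even. There is a non-decreasing primitive recursive function $D$ with the following property. Let $P$ be a flat pattern of size $m$, and let $R$ dominate $P$. Then, for all $T$ and $\eps$, there is a $(P,T,\eps)$-system of multiplicity $2$ which is exposed with $R$, has all its shared curves in $V_d$, and has at most $D(m)$ blocks.
\end{klemma}

It is essential that $D(m)$ does not depend on $T$, $\eps$, $R$, or the coefficients of $P$.

\begin{lemma}\label{reduce}
It suffices to prove Key-Lemma \ref{key} when $R$ is empty and $P_1,\dots,P_m\in V_{d-1}$.
\end{lemma}
\begin{proof}
We first remove the passengers. Decrease $\eps$ so that $\eps<\lc(r)-\lc(P_1)$ for all $r\in R$. Choose $L\ge1$ such that $T\subset[-L,L]$ and
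$$
r(z)>P_1(z)+\eps z^d\qquad\text{for all } |z|\ge L,\ r\in R.
$$
Take a $(P,T\cup\{-L,L\},\eps)$-system with shared curves in $V_d$ which is exposed without passengers. It is also a $(P,T,\eps)$-system. Let $x\in\gamma_{\beta'}T$ and $\beta\ne\beta'$. By (S3), $z=\gamma_\beta^{-1}x$ satisfies $|z|>L$. If $f$ is the first member of $\beta$, then (S2) gives
$$
(\gamma_\beta^{-1}f)(z)\le P_1(z)+\eps z^d<r(z).
$$
So $\gamma_\beta r$ does not attain the minimum at $x$. Hence the system is exposed with $R$.

Next, let $R$ be empty, and write $P_j=cx^d+\tilde P_j$ with $\tilde P_j\in V_{d-1}$. Given an exposed system for $\tilde P$, add $cx^d$ to all shared curves. Replace each $\gamma_\beta=(p,\delta,g)$ by $\gamma_\beta+c\,(x^d-(x-p)^d)$. By \eqref{zoom}, the result is an exposed system for $P$.
\end{proof}

\subsection{\sc The case $d=2$}
Let $P_j=\theta_jx+h_j$. For large $X$ put
$$
f_j(x)=\theta_j\,\frac{x^2-X^2}{2X}+h_j .
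$$
Take two blocks, with transformations $\gamma_+=(X,1,0)$ and $\gamma_-=(-X,-1,0)$, both having the members $f_1,\dots,f_m$. Then
$$
(\gamma_\pm^{-1}f_j)(z)=P_j(z)+\frac{\theta_j}{2X}z^2 .
$$
So (S1)--(S3) hold for large $X$. Condition (S4) is automatic, since every curve is a member of both blocks. This proves Key-Lemma \ref{key} for $d=2$, with $D(m)=2$.

\section{\sc Doubling: the case of general $d$}\label{secgeneral}

We first build systems of large multiplicity inside $V_{d-1}$, ignoring visibility. Until Section \ref{secproofkey}, the level $d$ may be odd or zero.

\begin{defn}
A system of level $d$ and multiplicity $\mu$ is {\it resolved} if its pattern and its shared curves lie in $V_{d-1}$, and its blocks are partitioned into $\mu$ {\it classes} so that each shared curve is a member of exactly one block of each class.
\end{defn}

\subsection{\sc Placing a block far away}
Let $d\ge1$, and let $P_j=\sum_{i<d}P_{j,i}\,x^i$ have top coefficient $\theta_j=P_{j,d-1}\ne0$. For $p,\delta>0$ define a polynomial in $V_{d-1}$ by
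\begin{equation}\label{phi}
\varphi_j^{p,\delta}(x)=\frac{\delta^{d-1}}{\theta_j(-p)^{d-1}}\,P_j\Big(\frac{x-p}{\delta}\Big)
=\sum_{i<d}\frac{P_{j,i}}{\theta_j}\Big(-\frac{\delta}{p}\Big)^{d-1-i}\Big(1-\frac xp\Big)^i .
\end{equation}
It looks like the constant $1$ near the origin, and like a multiple of $P_j$ near $p$. More precisely, let $p\to\infty$ with $\delta$ bounded. By the second expression in \eqref{phi}, $\varphi_j^{p,\delta}\to1$ in $V_{d-1}$, and the value $\varphi_j^{p,\delta}(x)$ stays bounded as long as $x/p$ does. By the first expression, for $\gamma=(p,\delta,g)\in G_d$ and any polynomial $\ell$,
\begin{equation}\label{far}
\gamma^{-1}\big(g+\ell\,\varphi_j^{p,\delta}\big)(z)=\frac{\ell(p+\delta z)}{\theta_j\,\delta\,(-p)^{d-1}}\;P_j(z).
\end{equation}

\subsection{\sc Resolved systems of any multiplicity}
For $\mu,m\ge1$, put $n_0(\mu,m)=m^\mu$. For $d\ge1$, put
$$
n_d(1,m)=m,\qquad n_d(\mu+1,m)=m\cdot n_{d-1}\big(m,\,n_d(\mu,m)\big).
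$$
For each fixed $d$, the function $n_d$ is primitive recursive.

\begin{prop}\label{resolved}
Let $d\ge0$ and $\mu\ge1$, and let $P$ be a pattern of size $m$ in $V_{d-1}$. For all $T$ and $\eps$ there is a resolved $(P,T,\eps)$-system of level $d$ and multiplicity $\mu$ with exactly $n_d(\mu,m)$ shared curves.
\end{prop}
\begin{proof}
We use induction on $d$, and for fixed $d$ induction on $\mu$. If $d=0$, all the polynomials are zero. Take $A=[m]^\mu$, let the blocks of the $i$-th class be the lines of this grid in direction $i$, and let the $\gamma_\beta$ be translations with disjoint windows. If $\mu=1$, take the pattern itself as the only block.

Now let $d\ge1$, and let us pass from $\mu$ to $\mu+1$. After a perturbation, the top coefficients $\theta_j$ of the $P_j$ are non-zero. Let $\cS$ be a resolved $(P,T,\eps)$-system of multiplicity $\mu$, with shared curves $u_1,\dots,u_n$, where $n=n_d(\mu,m)$. Denote its blocks by $\sigma$ and the set of all its test points by $T'$.

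The derivatives $u'=(u_1',\dots,u_n')$ form a pattern in $V_{d-2}$. For a small $\eta>0$, the induction on $d$ gives a resolved $(u',T',\eta)$-system $\cW$ of level $d-1$ and multiplicity $m$. Let $A$ be its index set and $B_1,\dots,B_m$ its classes. Then $|A|=n_{d-1}(m,n)$.

The curves of the new system are indexed by the pairs $(a,\beta)$, where $a\in A$ and $\beta$ is a block of $\cW$ containing $a$. There are $m|A|=n_d(\mu+1,m)$ such pairs.

\vspace{1mm}
{\it Step 1: integration.} Let $w_a\in V_{d-1}$ be an antiderivative of the $a$-th curve of $\cW$. For a block $\beta$ with $\gamma_\beta=(p,\delta,g)\in G_{d-1}$, choose an antiderivative $\tilde g$ of $g$, and put $\tilde\gamma_\beta=(p,\delta,\tilde g)\in G_d$. By \eqref{zoom}, $(\tilde\gamma_\beta^{-1}f)'=\gamma_\beta^{-1}(f')$ for every polynomial $f$.

For $a=\iota_\beta(i)$, choose the constant $k_{a,\beta}$ so that $\tilde\gamma_\beta^{-1}(w_a+k_{a,\beta})-u_i$ vanishes at $0$. The derivative of this polynomial has norm less than $\eta$. Therefore
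\begin{equation}\label{lift}
\|\tilde\gamma_\beta^{-1}(w_a+k_{a,\beta})-u_i\|<\eta .
\end{equation}
For each pair $(\beta,\sigma)$, form a block with transformation $\tilde\gamma_\beta\gamma_\sigma$, whose $j$-th member has index $(\iota_\beta(\iota_\sigma(j)),\beta)$. Put it in the class of $\sigma$. Its window lies in the window of $\beta$, so (S3) follows from (S3) for $\cW$ and for $\cS$. By \eqref{lift}, condition (S2) holds if $\eta$ is small enough in terms of $\cS$. Thus the curves $w_a+k_{a,\beta}$ form a resolved $(P,T,\eps)$-system of multiplicity $\mu$.

\vspace{1mm}
{\it Step 2: adjusting the constants.} For a fixed $\beta$, we may add the same constant to $\tilde\gamma_\beta$ and to all the $k_{a,\beta}$ without changing \eqref{lift}. For $\beta\in B_j$ we add $(-1)^{d-1}M\theta_j$. If $M>0$ is large enough, the new constants satisfy
\begin{equation}\label{const}
\Big\|\frac{k_{a,\beta}}{(-1)^{d-1}M\theta_j}\,P_j-P_j\Big\|<\eps\qquad\text{whenever }\beta\in B_j .
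\end{equation}
Fix such an $M$.

\vspace{1mm}
{\it Step 3: the new class.} Choose distinct numbers $\rho_a>0$, $a\in A$. For large $X$ put $p_a=\rho_aX$ and $\delta_a=Mp_a^{1-d}$, and define
$$
f_{a,\beta}=w_a+k_{a,\beta}\,\varphi_j^{p_a,\delta_a}\in V_{d-1}\qquad(\beta\in B_j).
$$
As $X\to\infty$, the $\delta_a$ stay bounded and $f_{a,\beta}\to w_a+k_{a,\beta}$. So for large $X$ the blocks $(\beta,\sigma)$ satisfy (S2) with the curves $f_{a,\beta}$.

For each $a\in A$ add a block with transformation $(p_a,\delta_a,w_a)$. Its $j$-th member is $f_{a,\beta}$, where $\beta$ is the block of $B_j$ containing $a$. Condition (S2) for this block follows from \eqref{far} and \eqref{const}, because $\delta_a(-p_a)^{d-1}=(-1)^{d-1}M$. For large $X$, the new windows are disjoint from each other and from the old ones. Every curve is a member of exactly one new block, so the new blocks form the $(\mu+1)$-st class.
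\end{proof}

\subsection{\sc Separating the classes}
In the system just constructed, the windows of different classes are interleaved. We need each class to occupy an interval of its own. Put
$$
\nu_d(0,m)=1,\qquad \nu_d(\mu+1,m)=\nu_d(\mu,m)\cdot n_d\big(\nu_d(\mu,m),\,m\big).
$$
For fixed $d$, this function is again primitive recursive.

\begin{prop}\label{ordered}
Let $d\ge1$ and $\mu\ge0$, and let $P$ be a pattern of size $m$ in $V_{d-1}$. Let $J_1,\dots,J_\mu$ be disjoint non-empty open intervals, and let $\eta>0$. For all $T$ and $\eps$ there is a resolved $(P,T,\eps)$-system of level $d$ and multiplicity $\mu$ such that the windows of the $i$-th class lie in $J_i$. It has exactly $\nu_d(\mu,m)$ shared curves, all of norm less than $\eta$.
\end{prop}
\begin{proof}
For $\mu=0$, take the zero polynomial and no blocks. Assume the statement for $\mu$, let $J_1,\dots,J_{\mu+1}$ be given, and put $n=\nu_d(\mu,m)$.

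By Proposition \ref{resolved}, there is a resolved $(P,T,\eps)$-system $\cW$ of multiplicity $n$, with classes $B_1,\dots,B_n$ and curves $(w_a)_{a\in A}$, where $|A|=n_d(n,m)$. Fix $p\in J_{\mu+1}$, and apply $\gamma=(p,\delta,0)$ to the whole system, replacing $w_a$ by $\gamma w_a$ and $\gamma_\beta$ by $\gamma\gamma_\beta$. Since $\deg w_a<d$, the polynomial $\gamma w_a=\delta^dw_a((x-p)/\delta)$ tends to $0$ as $\delta\to0$. So we may assume that all windows of $\cW$ lie in $J_{\mu+1}$, and that $\|w_a\|<\eta/2$ for all $a$.

For each $i\le\mu$, choose disjoint non-empty open intervals $J_{i,a}\subset J_i$, $a\in A$. For each $a$, apply the induction hypothesis to $J_{1,a},\dots,J_{\mu,a}$, with a small $\eta'<\eta/2$ in place of $\eta$. We get a system $\cS_a$ with curves $u_{a,1},\dots,u_{a,n}$. The curves of the new system are
$$
f_{a,r}=w_a+u_{a,r},\qquad (a,r)\in A\times[n].
$$

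A block $\sigma$ of $\cS_a$ gives a block with transformation $\gamma_\sigma+w_a$ and members $f_{a,\iota_\sigma(j)}$. These blocks form the first $\mu$ classes. A block $\beta\in B_r$ of $\cW$ gives a block with transformation $\gamma_\beta$ and members $f_{\iota_\beta(j),r}$. It satisfies (S2) if $\eta'$ is small enough in terms of $\cW$. Each $f_{a,r}$ is a member of exactly one block of this second kind, because $a$ lies in exactly one block of $B_r$. So these blocks form the last class. The windows are disjoint and lie in the required intervals by construction.
\end{proof}

\subsection{\sc Proof of Key-Lemma \ref{key} for $d\ge4$}\label{secproofkey}
Let $d\ge4$ be even. By Lemma \ref{reduce}, we may assume that $R$ is empty and $P_j\in V_{d-1}$. After perturbing and reordering the pattern, the top coefficients are non-zero and satisfy $\theta_1<\dots<\theta_m$.

Apply Proposition \ref{ordered} with $\mu=m$ and $J_i=(i,i+1)$. We get a resolved $(P,T,\eps)$-system with curves $(w_a)_{a\in A}$ and classes $B_1,\dots,B_m$, ordered from left to right. Its set of blocks $B$ satisfies $|B|=|A|=\nu_d(m,m)$. Let $c_a$ be the coefficient of $x^{d-1}$ in $w_a$. Perturbing the $w_a$, we may assume that the $c_a$ are distinct. Choose $C$ with $c_a+C>0$ for all $a$, and put $\rho_a=\sqrt{c_a+C}$.

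Since the classes are ordered in the same way as the $\theta_i$, we can choose numbers $\tau_\beta$, $\beta\in B$, which increase strictly from left to right and satisfy
\begin{equation}\label{slopes}
\|(\tau_\beta/\theta_i)P_i-P_i\|<\eps\qquad\text{for }\beta\in B_i .
\end{equation}
Let $\ell_\beta$ be the functions given by Lemma \ref{lines} for the windows and these numbers. Fix $M>0$ so large that
\begin{equation}\label{leftvisible}
w_a+M\ell_\beta<w_{a'}+M\ell_{\beta'}\quad\text{on }\gamma_\beta T,\qquad\text{for all }a,a'\in A\text{ and }\beta'\ne\beta .
\end{equation}
For large $X$ put $p_a=\rho_aX$ and $\delta_a=Mp_a^{2-d}$. For each block $\beta\in B_i$ and each $a$ in it, define
\begin{equation}\label{doubled}
f_{a,\beta}=w_a+M\ell_\beta\,\varphi_i^{p_a,\delta_a}-\frac{2\rho_a}{X}\,x^d\ \in V_d .
\end{equation}
These are the shared curves. There will be a {\it left block} for each $\beta\in B$ and a {\it right block} for each $a\in A$. The curve $f_{a,\beta}$ will be a member of the left block $\beta$ and of the right block $a$, so that the multiplicity is $2$.

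\vspace{1mm}
{\it Left blocks.} The left block $\beta$ has transformation $\gamma_\beta+M\ell_\beta$ and members $f_{\iota_\beta(j),\beta}$. As $X\to\infty$, we have $f_{a,\beta}\to w_a+M\ell_\beta$ in $V_d$. Hence, for large $X$, condition (S2) is inherited from the resolved system, and (S4) follows from \eqref{leftvisible}.

\vspace{1mm}
{\it Right blocks.} The right block $a$ has transformation $\gamma_a=(p_a,\delta_a,g_a)$, where
$$
g_a=w_a-\frac{2\rho_a}{X}\big(x^d-(x-p_a)^d\big)\in V_{d-1}.
$$
Its $i$-th member is $f_{a,\beta}$, where $\beta$ is the block of $B_i$ containing $a$. Since $d$ is even, $\delta_a(-p_a)^{d-1}=-Mp_a$. So \eqref{zoom} and \eqref{far} give
$$
(\gamma_a^{-1}f_{a,\beta})(z)=-\frac{\ell_\beta(p_a+\delta_az)}{\theta_i\,p_a}\,P_i(z)-\frac{2\rho_a}{X}z^d .
$$
As $X\to\infty$, this tends to $(\tau_\beta/\theta_i)P_i$ in $V_d$. By \eqref{slopes}, condition (S2) holds for large $X$.

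To check (S4), let $x=p_a+\delta_az$ with $z\in T$. Then $x/X\to\rho_a$. For any shared curve $f_{a',\beta'}$, the middle term of \eqref{doubled} at $x$ is $O(X)$. This is $o(x^{d-1})$, because $d\ge4$. Therefore
$$
\lim_{X\to\infty}\frac{f_{a',\beta'}(x)}{x^{d-1}}=c_{a'}-2\rho_{a'}\rho_a=(\rho_{a'}-\rho_a)^2-\rho_a^2-C .
$$
The limit is minimal exactly when $a'=a$. So, for large $X$, only members of the right block $a$ attain the minimum at $x$.

\vspace{1mm}
Finally, the left windows are fixed, and the right windows lie within bounded distance of the points $\rho_aX$. So (S3) holds for large $X$. There are $2\nu_d(m,m)$ blocks, and we may take $D(m)=\max_{1\le i\le m}2\nu_d(i,i)$. Key-Lemma \ref{key} is proved. \qed

\section{\sc Exposed systems of multiplicity $2^k$}\label{secrecursion}

\subsection{\sc The statement}
Fix an even $d\ge2$ and one of the two settings. Let $D$ be the function from Key-Lemma \ref{key}. Put $b_0(m)=1$, and for $k\ge1$ put
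\begin{equation}\label{sizes}
a_k(m)=D(m)\,b_{k-1}\big(mD(m)\big),\qquad h_k(m)=m\,a_k(m),\qquad b_k(m)=h_k^{\circ m}(1).
\end{equation}
All these functions are non-decreasing in $m$.

\begin{theorem}\label{main}
Let $P$ be a pattern of size $m$ in $V_d$, and let $R$ dominate $P$. For all $T$ and $\eps$, the following statements hold.
\begin{itemize}
\item[$(\mathrm{A}_k)$] If $k\ge1$ and $P$ is flat, there is a $(P,T,\eps)$-system of multiplicity $2^k$, exposed with $R$, with at most $a_k(m)$ blocks.
\item[$(\mathrm{B}_k)$] If $k\ge0$, there is a $(P,T,\eps)$-system of multiplicity $2^k$, exposed with $R$, with at most $b_k(m)$ blocks.
\end{itemize}
\end{theorem}

\subsection{\sc Substitution}
The proof repeatedly substitutes one system into the blocks of another. Let $\cS$ be a $(P,T,\eps)$-system exposed with $R$, and let $T'$ be the set of all its test points. Split its total family into two parts $Q$ and $R'$, where $Q$ is non-empty and consists of elements of $V_d$. Let $\cS'$ be a $(Q,T',\eta)$-system exposed with $R'$.

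The own curves of a block $\beta'$ of $\cS'$ correspond bijectively to the curves of the total family of $\cS$. Denote by $\beta'(f)$ the curve corresponding to $f$. It is a member of $\beta'$ if $f\in Q$, and it equals $\gamma_{\beta'}f$ if $f\in R'$. To each pair $(\beta',\beta)$, with $\beta$ a block of $\cS$, we attach the transformation $\gamma_{\beta'}\gamma_\beta$.

\begin{lemma}\label{substitution}
The convex hulls of the sets $\gamma_{\beta'}\gamma_\beta T$ are pairwise disjoint. If $\eta$ is small enough in terms of $\cS$ and $R$, then at each point of $\gamma_{\beta'}\gamma_\beta T$ the minimum of the total family of $\cS'$ is attained only by curves $\beta'(f)$ with $f$ an own curve of $\beta$.
\end{lemma}
\begin{proof}
The first claim follows from (S3) for the two systems. For the second, (S4) for $\cS'$ shows that the minimum is attained only by curves of the form $\beta'(f)$. Each curve $\gamma_{\beta'}^{-1}\beta'(f)$ either equals $f$, or is finite on $T'$ and is within $\eta$ of $f\in V_d$. Since $\gamma_{\beta'}$ preserves the vertical order, the claim follows from (S4) for $\cS$ and Remark \ref{open}.
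\end{proof}

\subsection{\sc Proof of Theorem \ref{main}}
For $(\mathrm{B}_0)$, take the pattern itself as the only block. It remains to prove two implications, for each $k\ge1$.

\subsubsection{\sc $(\mathrm{B}_{k-1})$ implies $(\mathrm{A}_k)$}
Let $P$ be flat. Decrease $\eps$ so that $\eps<\lc(r)-\lc(P_1)$ for all $r\in R$. Let $\cS$ be the system given by Key-Lemma \ref{key}. Let $Q$ be the family of its shared curves, and let $R'$ consist of the curves $\gamma_\beta r$. Then $Q$ lies in $V_d$ and has size at most $mD(m)$.

The group $G_d$ preserves $\lc$. So, by (S2), each $f\in Q$ satisfies $\lc(f)<\lc(P_1)+\eps$, and hence $R'$ dominates $Q$. For any $\eta>0$, statement $(\mathrm{B}_{k-1})$ gives a $(Q,T',\eta)$-system $\cS'$ of multiplicity $2^{k-1}$, exposed with $R'$.

Keep the shared curves of $\cS'$, and take the pairs $(\beta',\beta)$ as blocks. If $f$ is the $j$-th member of $\beta$, let $\beta'(f)$ be the $j$-th member of $(\beta',\beta)$. Each shared curve is then a member of $2^{k-1}\cdot2$ blocks. Condition (S2) holds for small $\eta$, by (S2) for $\cS$ and the continuity of $\gamma_\beta^{-1}$.

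The total family of the new system, with passengers $R$, is the total family of $\cS'$. The own curves of $(\beta',\beta)$ are the $\beta'(f)$ with $f$ an own curve of $\beta$. So (S3) and (S4) follow from Lemma \ref{substitution}. The number of blocks is at most $D(m)\,b_{k-1}(mD(m))=a_k(m)$.

\subsubsection{\sc $(\mathrm{A}_k)$ implies $(\mathrm{B}_k)$}
Perturb and reorder $P$ so that $\lc(P_1)<\dots<\lc(P_m)$ and $R$ still dominates $P$. Let $R_j$ be the family consisting of $P_{j+1},\dots,P_m$ and of $R$. We prove the following claim by induction on $j=1,\dots,m$.

\begin{quote}\it
There is a $((P_1,\dots,P_j),T,\eps)$-system of multiplicity $2^k$, exposed with $R_j$, which has at most $h_k^{\circ j}(1)$ blocks and all of whose shared curves are short.
\end{quote}

For $j=m$, the claim gives $(\mathrm{B}_k)$. For $j=1$, apply $(\mathrm{A}_k)$ to the pattern $(P_1)$ with passengers $R_1$. Then shorten those shared curves which lie in $V_d$, as Remark \ref{open} allows.

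Let $j>1$, and let $\cS$ be the system for $j-1$, with $N$ blocks. Let $Q$ consist of the $N$ curves $\gamma_\beta P_j$, and let $R'$ be the rest of the total family. All curves of $Q$ have $\lc$ equal to $\lc(P_j)$, so $Q$ is flat. A curve of $R'$ is either a shared curve of $\cS$, which is short, or is of the form $\gamma_\beta r$ with $r\in R_j$. So $R'$ dominates $Q$. For any $\eta>0$, statement $(\mathrm{A}_k)$ gives a $(Q,T',\eta)$-system $\cS'$ of multiplicity $2^k$, exposed with $R'$, with at most $a_k(N)$ blocks.

Again take the pairs $(\beta',\beta)$ as blocks. For $i<j$, the $i$-th member of $(\beta',\beta)$ is $\gamma_{\beta'}f$, where $f$ is the $i$-th member of $\beta$. The $j$-th member is $\beta'(\gamma_\beta P_j)$. Thus there are two kinds of shared curves.
\begin{itemize}
\item A curve $\gamma_{\beta'}f$, with $f$ a shared curve of $\cS$, is a member of $(\beta',\beta)$ for each of the $2^k$ blocks $\beta$ containing $f$. It satisfies (S2) because $f$ does.
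\item A shared curve of $\cS'$ is a member of $2^k$ blocks $\beta'$. In each of them it corresponds to $\gamma_\beta P_j$ for exactly one $\beta$. It satisfies (S2) for small $\eta$, by the continuity of $\gamma_\beta^{-1}$.
\end{itemize}
So the multiplicity is $2^k$. The remaining curves of the total family of $\cS'$ are exactly the $\gamma_{\beta'}\gamma_\beta r$ with $r\in R_j$. Hence Lemma \ref{substitution} gives (S3) and (S4), with passengers $R_j$. The number of blocks is at most $Na_k(N)=h_k(N)\le h_k^{\circ j}(1)$. Finally, shorten those shared curves which lie in $V_d$. This completes the induction.

Theorem \ref{main} is proved. \qed

\section{\sc The lower bounds}\label{secbounds}

\subsection{\sc Proof of Theorem 2}
Let $P$ be the given family, and let $T$ be the set of endpoints of its $q$ switches; we may assume $q\ge1$. Choose $\eps$ so small that changing each $P_j$ by a polynomial in $V_{d+2}$ of norm less than $\eps$ preserves the strictly lowest function at each point of $T$. Apply $(\mathrm{B}_k)$ with no passengers, in the polynomial or in the segment setting.

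By (S2) and (S4), each $\gamma_\beta$ maps the $q$ switches of $P$ to switches of the family of shared curves. By (S3), these $q|B|$ switches are disjoint. The number of shared curves is $n=m|B|/2^k$, so $q|B|=2^k(q/m)n$. Finally, $m\le n\le m\,b_k(m)\le F_{k+c}(m)$ by Lemma \ref{growth}. \qed

\subsection{\sc Proof of Theorem 1}
Fix $t$, and let $k\ge1$. The two polynomials $x$ and $-x$ have the switch $[-1,1]$. Apply Theorem 2 successively for $d=2,4,\dots,2t$, always with the same $k$. Use polynomials in the first $t-1$ steps, and either polynomials or segments in the last one. We get a family $\mathcal F$ of $n_*$ polynomials of degree at most $2t+2$, or of $n_*$ segments of degree at most $2t$, with $2^{tk}n_*/2$ disjoint switches.

Let $c$ be the largest of the $t$ constants from Theorem 2, and put $C=c+t+1$. Then
$$
n_*\le F_{k+c}^{\circ t}(2)\le F_{k+c+1}(t+1)\le F_{k+C}(k+C).
$$
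Given $n$ with $\alpha(n)\ge C+2$, take $k=\alpha(n)-C-1$. Then $n_*<n$, by the definition of $\alpha$.

Take $\lfloor n/n_*\rfloor$ horizontal translates of $\mathcal F$ whose switches lie in disjoint compact intervals $W_i$. Add $M\ell_i$ to all functions of the $i$-th translate, where the $\ell_i$ come from Lemma \ref{lines}. For large $M$, the switches of each translate are switches of the union. Add large constant functions, or constant segments, to bring the size of the family to exactly $n$. The number of disjoint switches is at least
$$
\Big\lfloor\frac n{n_*}\Big\rfloor\frac{2^{tk}n_*}{2}\ \ge\ \frac{n\,2^{tk}}{4}\ =\ 2^{-t(C+1)-2}\;n\,2^{t\alpha(n)} .
$$
The finitely many $n$ with $\alpha(n)<C+2$ are covered by decreasing $c_t$. \qed

\subsection{\sc Proof of Theorem 3}
The proof of Theorem 1 gives disjoint switches, so we only need to transfer them.

\begin{lemma}\label{transfer}
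Let $y(x,\xi)$ be defined near $(x_0,0)\in\RR\times\RR^N$, and differentiable in $\xi$ at $\xi=0$ for each $x$. Suppose that the $N$ functions $u_i(x)=\partial_{\xi_i}y(x,0)$ are of class $C^{N-1}$, with non-zero Wronskian at $x_0$. If $n$ polynomials (resp.\ segments) of degree less than $N$ have $q$ disjoint switches, then so do some $n$ functions $y(\cdot,\xi)$ (resp.\ restrictions of such functions to compact intervals).
\end{lemma}
\begin{proof}
After a linear change of $\xi$, we have $u_i(x_0+x)=x^i+o(|x|^{N-1})$ for $0\le i<N$. To a polynomial $f=\sum f_ix^i$ assign the parameters $\xi_i=\sigma h^{-i}f_i$, where $\sigma,h>0$. For every fixed $x$,
$$
\lim_{h\to0}\ \lim_{\sigma\to0}\ \frac{y(x_0+hx,\xi)-y(x_0+hx,0)}{\sigma}=\lim_{h\to0}\sum_if_ih^{-i}u_i(x_0+hx)=f(x).
$$
Choose first $h$ and then $\sigma$ small, the same for the whole family. The finitely many strict inequalities which define the switches are then preserved. The switches, and the domains of the segments, are transported by $x\mapsto x_0+hx$.
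\end{proof}

For (i), take $y=\sum\xi_iu_i$, where the $u_i$ form a basis of solutions. Their Wronskian does not vanish, and $2t+2\le N-1$.

For (ii), let $y(x,\xi)$ be the branch near $(x,y)=(1,1)$ of the curve
$$
y=x^e+\sum_{i+j\le e,\ i<e}\xi_{ij}\,x^iy^j .
$$
There are $N=e(e+3)/2$ parameters. The derivatives at $\xi=0$ are the distinct monomials $x^{i+ej}$, whose Wronskian at $x_0=1$ is a non-zero Vandermonde determinant. Apply Lemma \ref{transfer} to segments of degree $2t\le N-1$. For circles, use the branch of $y=\xi_0+\xi_1x+\xi_2(x^2+y^2)$ near the origin, where $u_i=x^i$. Adding a common multiple of $x^2$ to the quadratic segments beforehand ensures that $\xi_2\ne0$.

For (iii), take the polynomials of degree at most $2e$ given by Theorem 1, and add $K(1+x^{2e})$ to all of them. For large $K$ they become positive on $\RR$, and the switches are unchanged. A positive polynomial of degree $2e$ equals $|Z(x)|^2$ on $\RR$ for a complex polynomial $Z$ of degree $e$. These polynomials $Z$ are the required trajectories. \qed

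\appendix
\section{\sc The Ackermann hierarchy and the number of blocks}

We recall two standard facts, see [R]. First, for $m\ge2$, the number $F_k(m)$ exceeds $m$ and increases in both $k$ and $m$. In particular, $F_k^{\circ2}(m)\le F_{k+1}(m)$. Second, for every primitive recursive function $\psi$ there is an index $r$ such that $\psi(m)\le F_r(m)$ for all $m\ge2$.

\begin{lemma}\label{growth}
For each even $d\ge2$ there is an integer $c$ such that the functions \eqref{sizes} satisfy $m\,b_k(m)\le F_{k+c}(m)$ for all $k\ge1$ and $m\ge2$.
\end{lemma}
\begin{proof}
Put $\psi(m)=mD(m)$, so that $h_1=\psi$ and $h_{k+1}(m)=\psi(m)\,b_k(\psi(m))$. Choose $r$ such that $F_r(m)\ge\max(3\psi(m),m^2)$ for all $m\ge2$. We show by induction on $k$ that
$$
h_k(m)\le F_{r+k}^{\circ3}(m)\qquad\text{for all }m\ge2 .
$$
This is clear for $k=1$. Assume it for $k$, and write $F=F_{r+k+1}$. Then
$$
b_k(m)\le h_k^{\circ m}(2)\le F_{r+k}^{\circ3m}(2)\le F(3m),
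$$
and therefore
$$
h_{k+1}(m)\le F\big(3\psi(m)\big)^2\le F\big(F(m)\big)^2\le F^{\circ3}(m).
$$
This completes the induction. Finally,
$$
m\,b_k(m)\le h_{k+1}(m)\le F_{r+k+1}^{\circ3}(m)\le F_{r+k+3}(m),
$$
so we can take $c=r+3$.
\end{proof}

\end{document}
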